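\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{corol}[thm]{Corollary}
\numberwithin{equation}{section}

\title{The conformal spectrum of the two-boundary Temperley-Lieb chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the low-lying spectrum, for large $N$, of the Hamiltonian of the two-boundary Temperley-Lieb algebra in its $2^N$ dimensional representation. More generally we treat the open XXZ chain with anisotropy $0\le\cos\gamma<1$ and non-diagonal boundary fields. We prove that the rescaled eigenvalues converge, with the correct multiplicities, to those of $L_0-c/24$ on a sum of Virasoro Verma modules, as conjectured by Dubail, Jacobsen and Saleur. No relation between the two boundaries is imposed, and no hypothesis is made on the distribution of Bethe roots.
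\end{abstract}

\section{Introduction}

Critical lattice models built from the Temperley-Lieb (TL) algebra are expected to be described at large scales by conformal field theory \cite{B82,BCN,A86}. The most basic form of this expectation concerns the spectrum. On an open chain of $N$ sites the low-lying eigenvalues of the Hamiltonian should be
\[
Ne_\infty+e_s+\frac{\pi v}{N}\Bigl(L_0-\frac{c}{24}\Bigr)+o(1/N),
\]
with multiplicities given by Virasoro characters.

In this paper we prove this for the two-boundary Temperley-Lieb (2BTL) algebra. De Gier and Nichols \cite{GN} showed that this algebra has a family $W^{(N)}(b)$ of $2^N$ dimensional representations, realised on the XXZ chain with general boundary fields. Its conformal spectrum was predicted from field theory by Affleck \cite{A98}, and for the loop model by Dubail, Jacobsen and Saleur \cite{DJS}, see also \cite{GNPR}.

The prediction has been checked at the free fermion point \cite{BW,CGS}. Away from this point the evidence comes from numerics and from Bethe Ansatz calculations \cite{ABBBQ,AN,CGJS}, which assume a pattern for the roots. The conventional Bethe Ansatz moreover applies only at the exceptional values of $b$ \cite{N04,GN}. Rigorous work on the periodic chain \cite{YY,K18,DKKMT} controls the lowest state of each sector and certain given Bethe states, but does not show that these exhaust the low-lying spectrum. To our knowledge the complete conformal spectrum has not been established for an XXZ chain at any non-zero anisotropy.

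The model is defined in Section~\ref{sec:model}. Our main result is Theorem~\ref{thm:main}, and its 2BTL form is Corollary~\ref{cor:TL}. In Section~\ref{sec:transfer} we use the unitarity of the fused $R$-matrix to show that \emph{every} eigenvalue of the transfer matrix obeys the inversion relation up to a small explicit error. Julia's lemma then bounds the energy from below and restricts the zeros of low-lying eigenvalues. As a consequence these eigenvalues have scaling limits, which we describe in Section~\ref{sec:scaling}.

In Section~\ref{sec:quant} we attach Bethe roots to an arbitrary scaling limit and prove, in Theorem~\ref{thm:quant}, that its energy lies in an explicit discrete set. The multiplicities therefore cannot change when the parameters are varied, and in Section~\ref{sec:count} we read them off at the free fermion point.

Several ingredients are borrowed. The analysis of functional relations in a strip goes back to Baxter \cite{B82} and to Kl\"umper and Pearce \cite{KP}. The scaling limit is that of Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ}. The auxiliary function $\fa$ and the dilogarithm calculation follow \cite{KBP,DdV}. The subharmonicity and winding arguments for recurrences are adapted from Herman \cite{H83} and Avila \cite{Av}.

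\section{Definition of the model}
\label{sec:model}

Throughout, $0<\gamma\le\pi/2$, $\eta=i\gamma$ and $f^\pm(x)=f(x\pm\eta/2)$.

\subsection{The spin chain}

\begin{defn}
A pair $(\zeta,\rho)\in\C^2$ is admissible if there are $r,r'\in\C\setminus(-\infty,0]$ such that $\zeta^2=-(1-r)(1-r')$ and $\rho=\sqrt r\sqrt{r'}$, with principal square roots. We then put
\[
g(x)=(1+r\sinh^2x)(1+r'\sinh^2x)=\cosh^2x+(\zeta^2+\rho^2\cosh^2x)\sinh^2x .
\]
\end{defn}

The function $g$ has no real zeros. The admissible pairs form a connected set, as one sees by moving $r$ to $1$. All real pairs with $\rho>0$ are admissible.

\begin{defn}
For admissible $(\zeta_1,\rho_1)$, $(\zeta_2,\rho_2)$ and $\phi\in\C$, the Hamiltonian on $(\C^2)^{\otimes N}$ is
\begin{align*}
H_N={}&-\frac12\sum_{j=1}^{N-1}\bigl(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}-\cos\gamma\,\sigma^z_j\sigma^z_{j+1}\bigr)\\
&-\frac{\sin\gamma}2\Bigl(\zeta_1\sigma^z_1+\rho_1\sigma^x_1+\zeta_2\sigma^z_N+\rho_2(\cos\phi\,\sigma^x_N+\sin\phi\,\sigma^y_N)\Bigr).
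\end{align*}
\end{defn}

Up to a rotation about the $z$-axis this includes all real boundary fields with non-zero transverse parts. The angle between these parts is $\phi$.

\begin{defn}
With $g_1,g_2$ the functions attached to the two boundaries, let
\begin{align*}
d(x)&=g_1(x)g_2(x)\sinh(2x+2\eta)\sinh(2x-2\eta),\\
\Delta(x)&=\frac{d(x)\,\bigl(\sinh(x+\eta)\sinh(x-\eta)\bigr)^{2N}}{\sinh(2x+\eta)\sinh(2x-\eta)} .
\end{align*}
For $\gamma<\pi/2$ the reference energy is
\begin{equation}
\label{eq:E0}
E^0_N=-\frac{\sin\gamma}{4\gamma}\int_\R\frac{\Delta'(y)}{\Delta(y)}\frac{dy}{\sinh(\pi y/\gamma)}-\frac N2\cos\gamma+\frac{\sin^2\gamma}{2\cos\gamma}.
\end{equation}
\end{defn}

This has the form $Ne_\infty+e_s$ and does not depend on $\phi$. It extends continuously to $\gamma=\pi/2$. Indeed, the only singular factor of $\Delta$ is $\sinh^22y+\sin^22\gamma$. In its contribution, replace $1/\sinh(\pi y/\gamma)$ by $2\gamma/(\pi\sinh2y)$. The error tends to $0$ as $\gamma\to\pi/2$, and the new contribution is $-1/(2\cos\gamma)$, which cancels the pole in \eqref{eq:E0}.

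We put $v=\pi\sin\gamma/\gamma$ and
\[
\hat H_N=\frac N{\pi v}\bigl(H_N-E^0_N\bigr).
\]

\begin{thm}
\label{thm:main}
Let $\mathcal S$ be the multiset in which each number
\[
\frac{(\phi+2\pi k)^2}{4\pi(\pi-\gamma)}+n-\frac1{24},\qquad k\in\Z,\quad n\ge0,
\]
is repeated $p(n)$ times, $p(n)$ being the number of partitions of $n$. Let $K\in\R$ not be the real part of an element of $\mathcal S$. As $N\to\infty$, the eigenvalues of $\hat H_N$ with real part less than $K$, counted with algebraic multiplicity, converge to the elements of $\mathcal S$ with real part less than $K$.
\end{thm}

\subsection{The two-boundary Temperley-Lieb Hamiltonian}

The 2BTL algebra \cite{GN} has generators $e_0,\dots,e_N$, and $e_i$ commutes with $e_j$ for $|i-j|>1$. The remaining relations are
\[
e_i^2=2\cos\gamma\,e_i,\quad e_ie_{i\pm1}e_i=e_i\quad(1\le i\le N-1),\qquad e_0^2=s_1e_0,\quad e_N^2=s_2e_N,
\]
where $s_j=\sin\omega_j\gamma/\sin(\omega_j+1)\gamma$. Let $I_1$ and $I_2$ be the products of the generators with odd and with even index. On $W^{(N)}(b)$ one has $I_1I_2I_1=bI_1$. The parameter $\theta$ of \cite{GN} is given by
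\begin{equation}
\label{eq:b}
2b\sin(\omega_1+1)\gamma\,\sin(\omega_2+1)\gamma=
\begin{cases}\cos\theta\gamma-\cos(\omega_1+\omega_2+1)\gamma,&N\text{ even},\\ \cos(\omega_1-\omega_2)\gamma-\cos\theta\gamma,&N\text{ odd}.\end{cases}
\end{equation}
With $\ell=\pi/\gamma$, put
\[
c=1-\frac6{\ell(\ell-1)},\qquad h_{r,s}=\frac{(\ell r-(\ell-1)s)^2-1}{4\ell(\ell-1)}.
\]

\begin{corol}
\label{cor:TL}
Let $0<\omega_1,\omega_2<\ell-1$, $a_1,a_2>0$ and $\theta\in\C$. Consider $-a_1e_0-a_2e_N-\sum_{i=1}^{N-1}e_i$ on $W^{(N)}(b)$. Subtract a bulk and a surface energy, which do not depend on $\theta$, and multiply by $N/\pi v$. As $N\to\infty$ with fixed parity, the spectrum converges, in the sense of Theorem~\ref{thm:main}, to that of $L_0-c/24$ on the direct sum of the Verma modules with weights
\[
h_{\theta+j,\theta},\qquad j\in\Z,\quad j\equiv N \pmod 2 .
\]
\end{corol}

\begin{proof}
The relations are satisfied by
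\begin{align*}
e_i&=\tfrac12\bigl(\sigma^x_i\sigma^x_{i+1}+\sigma^y_i\sigma^y_{i+1}+\cos\gamma\,(1-\sigma^z_i\sigma^z_{i+1})+i\sin\gamma\,(\sigma^z_i-\sigma^z_{i+1})\bigr),\\
e_0&=\frac{\sin\omega_1\gamma-i\cos\omega_1\gamma\,\sigma^z_1+\sigma^x_1}{2\sin(\omega_1+1)\gamma},\qquad
e_N=\frac{\sin\omega_2\gamma+i\cos\omega_2\gamma\,\sigma^z_N+\cos\phi\,\sigma^x_N+\sin\phi\,\sigma^y_N}{2\sin(\omega_2+1)\gamma}.
\end{align*}
Here $I_1$ and $I_2$ have rank one, so $b=\tr I_1I_2$. Straightening the arcs reduces this trace to $N=2$ or $N=1$. One finds \eqref{eq:b}, with $\phi=\theta\gamma$ for $N$ even and $\phi=\pi-\theta\gamma$ for $N$ odd. For generic parameters $W^{(N)}(b)$ is the only irreducible representation with $I_1\neq0$ and this value of $b$ \cite{GN}. Hence the two representations have the same characteristic polynomials for all parameters.

Up to a constant, our operator is $H_N$ with
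\[
\rho_j=\frac{a_j}{\sin\gamma\,\sin(\omega_j+1)\gamma},\qquad \zeta_j=\pm i(1-\rho_j\cos\omega_j\gamma).
\]
These pairs are admissible, because $rr'=\rho_j^2$ and $r+r'=\rho_j^2\sin^2\omega_j\gamma+2\rho_j\cos\omega_j\gamma>-2\rho_j$. Finally,
\[
\frac{(\theta\gamma+\pi j)^2}{4\pi(\pi-\gamma)}-\frac1{24}=h_{\theta+j,\theta}-\frac c{24}.\qedhere
\]
\end{proof}

\begin{remark}
The exceptional values of $\theta$ are included, but we do not determine how the levels are then shared among the composition factors. We also do not treat $\gamma>\pi/2$, vanishing transverse fields, or the convergence of traces.
\end{remark}

\section{The transfer matrix}
\label{sec:transfer}

In this section and the next we take $\gamma<\pi/2$ and $N$ large. The parameters range over a compact set on which $\gamma$ is allowed to reach $\pi/2$. Positive constants $C$, $\epsilon$ are uniform on this set, and may change from line to line.

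\subsection{The inversion relation}

Let $R(u)$ be the symmetric six-vertex matrix with weights $\sinh(u+\eta)$, $\sinh u$, $\sinh\eta$. For $B\in\C^3$ let
\[
K(u;B)=\cosh u+i\sinh u\,\bigl(B_z\sigma^z+\cosh u\,(B_x\sigma^x+B_y\sigma^y)\bigr).
\]
With $\phi'=\phi+(N-1)\pi$, we set
\[
K^{L}(u)=K\bigl(u;(\rho_1,0,\zeta_1)\bigr),\qquad K^{R}(u)=K\bigl(u+\eta;(\rho_2\cos\phi',\rho_2\sin\phi',\zeta_2)\bigr).
\]
The double-row transfer matrix is defined by
\[
t(u+\eta/2)=\tr_0\,K^R_0(u)\,R_{0N}(u)\cdots R_{01}(u)\,K^L_0(u)\,R_{01}(u)\cdots R_{0N}(u).
\]
We use the following standard facts \cite{S88,dVGR,N04}.

\begin{prop}
\label{prop:standard}
The matrices $t(x)$ commute, and $t$ is entire, even and $i\pi$-periodic. As $\re x\to+\infty$,
\[
(e^x/2)^{-2N-4}\,t(x)\to\pm2\rho_1\rho_2\cos\phi .
\]
The value $t(\eta/2)$ is a non-zero scalar. After conjugation by $\sigma^z$ on the even sites,
\[
H_N=\frac{\sinh\eta}2\,\frac{t'(\eta/2)}{t(\eta/2)}-\frac N2\cos\gamma+\frac{\sin^2\gamma}{2\cos\gamma}.
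\]
\end{prop}

Every eigenvalue $E$ of $H_N$ has an eigenvector common to all $t(x)$. From now on $t(x)$ denotes the corresponding eigenvalue. We define $Y$ by
\[
t^+t^-=\Delta\,(1+Y).
\]

\begin{prop}
\label{prop:fusion}
The function $d\,Y$ is holomorphic for $|\im x|\le\gamma/2$, and there
\[
|d(x)Y(x)|\le Ce^{12|\re x|}\,\bigl|\tanh(\pi x/2\gamma)\bigr|^{2N}.
\]
\end{prop}

\begin{proof}
This is proved in Appendix~\ref{ap:fusion}.
\end{proof}

For small $\epsilon$, let $\Omega$ be the region $|\im x|\le\epsilon\min(1,|\re x|)$. There $|d(x)|\ge\epsilon' e^{12|\re x|}\min(1,|x|^2)$ for some $\epsilon'>0$. Hence
\begin{equation}
\label{eq:Y}
|Y(x)|\le C\,\bigl|\tanh(\pi x/2\gamma)\bigr|^{2N-2}
\end{equation}
on $\Omega$, and also on the part of the strip $|\im x|\le\gamma/2$ where $|\re x|\ge C$. The right hand side is small until $|\re x|$ is close to
\[
x_N=\frac\gamma\pi\log4N .
\]

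\subsection{Low-lying eigenvalues}

Take the even branch of $\log\Delta$ on $\R$, and for $|\im x|<\gamma/2$ define
\[
\log w(x)=\int_\R\frac{\log\Delta(y)\,dy}{2\gamma\cosh(\pi(x-y)/\gamma)},\qquad \tau_N(x)=\frac{t(x)}{w(x)} .
\]
The function $w$ is even, is holomorphic and non-zero on the closed strip, and continues meromorphically by $w^+w^-=\Delta$. Proposition~\ref{prop:standard} and \eqref{eq:E0} give
\begin{equation}
\label{eq:tauN}
\tau_N^+\tau_N^-=1+Y,\qquad \tau_N(+\infty)=\pm2\cos\phi,\qquad E-E^0_N=\frac{i\sin\gamma}2\,\frac{\tau_N'(\eta/2)}{\tau_N(\eta/2)} .
\end{equation}
Let $\lambda=N(E-E^0_N)/\pi v$ be the corresponding eigenvalue of $\hat H_N$.

\begin{prop}
\label{prop:julia}
Every eigenvalue satisfies $\re\lambda\ge-C$. For each $K$ there is an $X_0$ such that the following holds whenever $\re\lambda\le K$. The function $\tau_N$ has no zeros in the rectangle $|\re x|\le x_N-X_0$, $|\im x|\le\gamma/2$, and $|\tau_N|\ge1/2$ at the real points of this rectangle.
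\end{prop}

\begin{proof}
Let $F(x)=\tau_N(x)\overline{\tau_N(\bar x)}$. This is bounded in the strip, and $|F(y\pm\eta/2)|=|1+Y(y)|$ for real $y$. Let $O$ be the bounded function in the strip, with $|O|\ge1$, whose boundary modulus is $1+C\tanh^{2N-2}(\pi y/2\gamma)$. By \eqref{eq:Y} the quotient $S=F/O$ satisfies $|S|\le1$ and $|S(\eta/2)|=1$.

By the Poisson formula, the normal derivative of $\log|O|$ at $\eta/2$ is of order
\[
\int_\R\tanh^{2N-2}(\pi y/2\gamma)\,\frac{\cosh(\pi y/\gamma)}{\sinh^2(\pi y/\gamma)}\,dy=O(1/N).
\]
Since $\tau_N$ is even, \eqref{eq:tauN} shows that the outward derivative of $\log|S|$ at $\eta/2$ is
\[
\Theta=\frac4{\sin\gamma}\re(E-E^0_N)+O(1/N).
\]
This is non-negative, which proves the first claim.

If $\re\lambda\le K$ then $\Theta=O(1/N)$. Write $\pi x/\gamma=\alpha+i\beta$. Julia's lemma, transported to the strip, gives
\begin{equation}
\label{eq:julia}
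\frac{1-|S(x)|}{1+|S(x)|}\le C\Theta\,\frac{\cosh\alpha-\sin\beta}{\cos\beta}.
\end{equation}
On the real line $|\tau_N|^2=|F|\ge|S|$, so the lower bound follows for large $X_0$.

Suppose that $\tau_N$ has a zero $x$ in the rectangle. By evenness we may take $\beta\ge0$. Then \eqref{eq:julia} forces $\pi/2-\beta\le C(\cosh\alpha-1)/N$. For large $X_0$ this places $x-\eta/2$ in the part of $\Omega$ where $|Y|<1$. There $\Delta$ is finite and non-zero, so $\tau_N(x-\eta)$ is finite. This contradicts $\tau_N(x)\tau_N(x-\eta)=1+Y(x-\eta/2)\ne0$.
\end{proof}

\section{The scaling limit}
\label{sec:scaling}

We write
\[
D(x)=e^{-\pi x/\gamma},\qquad\text{so that}\qquad D^\pm=\mp iD,\quad D(x+\eta)=-D(x).
\]

\begin{defn}
A scaling function for $(\gamma,\phi)$ is an entire function $\tau$ with the following properties. The last three concern the limit $\re x\to-\infty$.
\begin{enumerate}
\item[(S1)] $\tau(x+i\pi)=\tau(x)\,e^{-iD(x)-iD(x+i\pi)}$.
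\item[(S2)] $\tau(x)\to\pm2\cos\phi$ as $\re x\to+\infty$, uniformly in horizontal strips.
\item[(S3)] $\tau(x)=1+O(e^{\pi\re x/\gamma})$ for $|\im x|\le2\gamma/3$.
\item[(S4)] $\tau^+\tau^--1=O(|e^{-D(x)}|)$ for $|\im x|\le\gamma/2$.
\item[(S5)] $\tau(x)e^{iD(x)}=O(1)$ for $\gamma\le\im x\le\pi-\gamma$.
\end{enumerate}
Its energy is $-J/2\pi$, where
\begin{equation}
\label{eq:J}
J=\lim_{\re x\to-\infty}\frac1{2\pi i}\int_{x-\eta/2}^{x+\eta/2}D\,d\log\tau\qquad(|\im x|\le\gamma/6).
\end{equation}
\end{defn}

The limit exists by (S4), since the derivative of the integral with respect to $x$ is $-iD\,(\log\tau^+\tau^-)'$.

\begin{prop}
\label{prop:limit}
Let $N\to\infty$ and let the parameters converge, the limit $\gamma=\pi/2$ being allowed. Let $\lambda_N$ be eigenvalues of $\hat H_N$ whose real parts are bounded above. Along a subsequence, $\pm\tau_N(x_N+x)$ converges locally uniformly to a scaling function, and $\lambda_N$ converges to its energy.
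\end{prop}

\begin{proof}
The proof uses Propositions~\ref{prop:fusion} and \ref{prop:julia} together with the maximum principle. The details are in Appendix~\ref{ap:limit}.
\end{proof}

\section{Quantisation of the energy}
\label{sec:quant}

The aim of this section is the following result.

\begin{thm}
\label{thm:quant}
If $\im\phi\ne0$, the energy of any scaling function for $(\gamma,\phi)$ belongs to
\[
\mathcal Q=\Bigl\{\frac{(\phi+\pi k)^2}{4\pi(\pi-\gamma)}+n-\frac1{24}\ :\ k,n\in\Z\Bigr\}.
\]
\end{thm}

We fix such a function $\tau$. An $i\pi$-periodic function is regarded as a function of $z=e^{-2x}$. Thus a vertical line becomes a circle, and the half-plane to its right becomes a disc.

\subsection{The reduced recurrence}

Consider Baxter's equation
\begin{equation}
\label{eq:TQ}
\psi(x+\eta)+\psi(x-\eta)=\tau(x)\psi(x)
\end{equation}
as a recurrence on a sequence $x+n\eta$, where $X=\re x$ is large and negative. We call a point \emph{inner} if $-\gamma/2<\im x\le\gamma/2$ modulo $\pi$, and \emph{outer} otherwise. No two consecutive points are inner.

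Define $G_l$ for $l\in\Z$ by $G_0=iD/2$ and $G_l(x)-G_{l-1}(x)=iD(x-il\pi)$. At an outer point with $l\pi<\im x<(l+1)\pi$ we write $\psi=e^{G_l}\hat\psi$.

\begin{lemma}
\label{lem:reduced}
There is a constant $V_\infty$ such that the values at consecutive outer points satisfy
\[
a_n\hat\psi_{n+1}+a_{n-1}\hat\psi_{n-1}=V_n\hat\psi_n,\qquad a_n=1+O(e^{\epsilon X}),\quad V_n=V_\infty+O(e^{\epsilon X}).
\]
\end{lemma}

\begin{proof}
By (S1) it suffices to look at one period. At an inner point we substitute $\psi(x)=(\psi(x+\eta)+\psi(x-\eta))/\tau(x)$. The exponentials cancel, and each $a_n$ is either $1$ or the value of $1/\tau$ at an inner point. For $\gamma/2<\im x\le\pi-\gamma/2$ the potential is
\[
V(x)=e^{iD(x)}\tau(x)-\mathbf 1_{\im x\le3\gamma/2}\,\frac{e^{iD(x)}}{\tau(x-\eta)}-\mathbf 1_{\im x>\pi-3\gamma/2}\,\frac{e^{-iD(x-i\pi)}}{\tau(x-i\pi+\eta)} .
\]
This is bounded. For $\gamma\le\im x\le\pi-\gamma$ each term is bounded, by (S3) and (S5). For $\im x\le\gamma$ the last term is bounded, and the first two combine to $e^{iD(x)}(\tau(x)\tau(x-\eta)-1)/\tau(x-\eta)$, which is bounded by (S4). The case $\im x\ge\pi-\gamma$ is symmetric.

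Now glue the two edges of the strip to form a cylinder of circumference $\pi-\gamma$. On it $V$ is piecewise holomorphic. Its jumps on the lines $\im x=3\gamma/2$ and $\im x=\pi-3\gamma/2$ are $O(e^{-D(X)})$. Its jump on the seam is
\[
e^{D}(\tau^+\tau^--1)(1/\tau^--1/\tau^+)=O(e^{\pi X/\gamma}).
\]
The jumps are holomorphic, and are $O(e^{\pi X/\gamma})$, near these lines. Subtracting their Cauchy integrals, which are $O(e^{\epsilon X})$, leaves a bounded holomorphic function on a half-cylinder. Such a function tends exponentially fast to a constant.
\end{proof}

For even $n$, let $P_n(x)$ be the value $\psi(x)$ of the solution with $\psi(x-(n+1)\eta)=0$ and $\psi(x-n\eta)=1$. This is the continuant of $\tau(x-\eta),\dots,\tau(x-n\eta)$. Under $x\to x+i\pi$ consecutive entries acquire reciprocal factors, so $P_n$ is periodic. By (S2) it is an entire function of $z$, and its value at $z=0$ is $\sin(n+1)\phi/\sin\phi$.

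\begin{lemma}
We have $V_\infty\notin[-2,2]$.
\end{lemma}

\begin{proof}
Suppose otherwise. For $X$ negative enough, the solutions of the reduced recurrence then grow no faster than $e^{n|\im\phi|/2}$. The factors $e^{G_l}$ change the mean of $\log|P_n|$ over the circle $\re x=X$ only by an amount bounded in $n$. Indeed, $G_l$ is a geometric sum, and is bounded in $l$ unless $D$ is $i\pi$-periodic. In that case $G_l=i(l+\frac12)D$, and $D$ has mean zero.

The mean of $\log|P_n|$ is therefore at most $n|\im\phi|/2+O(1)$. By subharmonicity it is at least the value at $z=0$, which is $n|\im\phi|+O(1)$. This is a contradiction.
\end{proof}

\subsection{Bethe roots}

Write $V_\infty=\mu+\mu^{-1}$ with $|\mu|>1$. For $X$ negative enough the reduced recurrence has an exponential dichotomy. On each sequence there is thus a solution $\psi$, unique up to scale, with $\hat\psi_{n+1}/\hat\psi_n=\mu+O(e^{\epsilon X})$. We define
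\[
\Lambda(x)=\frac{\psi(x+\eta)}{\psi(x)},\qquad \fa(x)=\frac{\psi(x+\eta)}{\psi(x-\eta)}.
\]
These are locally uniform limits of ratios of continuants started at outer points, so they are meromorphic. The function $\fa$ is periodic, and
\begin{equation}
\label{eq:riccati}
\Lambda(x)+\frac1{\Lambda(x-\eta)}=\tau(x),\qquad \fa(x)=\Lambda(x)\Lambda(x-\eta),\qquad \Lambda=\frac{\tau}{1+1/\fa}.
\end{equation}
At inner points the definition of $\hat\psi$ gives
\begin{equation}
\label{eq:inner}
\fa(x)=\mu\,e^{-iD(x)}\bigl(1+O(e^{\epsilon X})\bigr),\qquad \psi(x)=\psi(x-\eta)\,\frac{1+\fa(x)}{\tau(x)}.
\end{equation}
So $\psi$ vanishes only at the simple zeros of $1+\fa$, which approach the real axis.

Let $f(x)=1+\fa(x)$ if $|\im x|\le\gamma/4$ modulo $\pi$, and $f(x)=1$ otherwise. For $\gamma/4\le\pm\im x\le\gamma/2$ the function $\fa^{\pm1}$ is very small. Hence \eqref{eq:inner} gives, for $-5\gamma/4<\im x\le\pi-5\gamma/4$,
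\begin{equation}
\label{eq:global}
\log|\fa(x)|=\mathbf 1_{\im x\le3\gamma/4}\,\re\bigl(-iD(x)\bigr)+\log\Bigl|\frac{f(x+\eta)}{f(x-\eta)}\Bigr|+O(1).
\end{equation}

\begin{prop}
The function $\fa$ extends meromorphically to all $z\in\C$, and $\fa=e^{\pm2i\phi}$ at $z=0$.
\end{prop}

\begin{proof}
Choose a circle $\re x=X$ on which neither $\psi$ nor the solution with ratio close to $\mu^{-1}$ vanishes. By \eqref{eq:inner} and its analogue for that solution, it suffices that $D(X)$ avoid small neighbourhoods of two values modulo $2\pi$. The initial condition defining $P_n$ is then uniformly transverse to the decaying solution. Therefore
\[
P_{n+2}(x+\eta)/P_n(x-\eta)\to\fa(x)
\]
uniformly near the circle.

Far to the left, the zeros and poles of $\fa$ occur in pairs with equal real parts, so its winding number on such circles is constant. By \eqref{eq:global} the mean of $\log|\fa|$ stays bounded as $X\to-\infty$, because the two explicit terms have mean zero. Jensen's formula shows that the winding number is $0$.

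It follows that for large $n$ the functions $P_{n+2}$ and $P_n$ have equally many zeros in the disc. Our approximations therefore have a bounded number of poles there, and their limit extends meromorphically. The identity $(1+\fa^+)(1+1/\fa^-)=\tau^+\tau^-$ continues to hold, and it gives the value at $z=0$.
\end{proof}

The set $\mathcal Q$ is even in $\phi$, so we may assume that $\fa=e^{2i\phi}$ at $z=0$. We extend $\Lambda$ by \eqref{eq:riccati}, and call its poles, counted with multiplicity, the \emph{roots}. By \eqref{eq:riccati} the zeros of $\Lambda$ are the roots shifted by $-\eta$. In particular no two roots differ by $\eta$. At each root we have the Bethe equation $\fa=-1$. Modulo $i\pi$, every right half-plane contains finitely many roots. We know nothing further about their positions.

\subsection{The sum of the Bethe equations}

Choose $x_*$ far to the left and close to the real axis, with $\fa(x_*)=1$. Let $x_1,\dots,x_M$ be the roots to its right, modulo $i\pi$. We use three paths starting at $x_*$.
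\begin{itemize}
\item The paths $\Gamma_\pm$ run vertically to $\im x=\pm\gamma/4$, and then horizontally to $-\infty$. They enclose the remaining roots.
\item The path $\Gamma_0$ runs almost horizontally to $+\infty$, avoiding the points $x_j$ and $x_j\pm\eta$ modulo $i\pi$.
\end{itemize}
Put $n_j=1$ if $x_j$ can be represented between $\Gamma_0-\eta$ and $\Gamma_0+\eta$, and in that case use this representative. Put $n_j=0$ otherwise.

On the union $\Gamma$ of the paths write $\fa=e^{-iZ}$, with $Z(x_*)=0$. On $\Gamma_\pm$ we have $|\fa^{\pm1}|\le1$, and we put $L_\pm=\log(1+\fa^{\pm1})$. Define a complex measure $\nu_c$ on $\Gamma$ by
\[
\nu_c=\frac{dL_+}{2\pi i}\ \text{ on }\Gamma_+,\qquad
\nu_c=-\frac{dL_-}{2\pi i}+\frac{d(Z-D)}{2\pi}\ \text{ on }\Gamma_-,\qquad
\nu_c=\frac{dD}{2\pi}\ \text{ on }\Gamma_0 .
\]
By \eqref{eq:inner} it is finite. Let $\nu=\nu_c+\sum_j\delta_{x_j}$. Formally this is the counting measure of all the roots, minus the density $-D'/2\pi$. Its total mass is
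\begin{equation}
\label{eq:mass}
m=M+\frac{(Z-D)(-\infty)}{2\pi}.
\end{equation}

Let $e^{i\vartheta(x)}=\sinh(\eta+x)/\sinh(\eta-x)$. We choose the branches of $\vartheta(x-y)$ as follows.
\begin{itemize}
\item For $x,y\in\Gamma$ we take the odd branch, with $\vartheta(\pm\infty)=\mp(\pi-2\gamma)$.
\item For $y\in\Gamma$ we take $\vartheta(x_j-y)$ continuous in $y$ and tending to $-(\pi-2\gamma)$ as $y\to-\infty$. We set $\vartheta(y-x_j)=-\vartheta(x_j-y)$.
\item The values $\vartheta(x_j-x_k)$ are needed only modulo $2\pi$.
\end{itemize}
Put $W(x)=\int\vartheta(x-y)\,\nu(dy)$. Congruences below are modulo $2\pi\Z$.

\begin{lemma}
\label{lem:rep}
There is a constant $A\equiv2\phi+(\pi-2\gamma)m$ such that
\[
W=D-A-Z\ \text{ on }\Gamma,\qquad W(x_j)\equiv n_jD(x_j)-A+\pi .
\]
\end{lemma}

\begin{proof}
Let $\Phi_0(x)=\int\coth(x-y)\,\nu(dy)$, and add $\fa'/(1+\fa)$ to it in the region enclosed by $\Gamma_\pm$, modulo $i\pi$. By the Plemelj formulas the result has no jump across $\Gamma_+$. It has the jump $-iD'$, from below to above, across the curve $\Gamma'=\Gamma_-\cup\Gamma_0$. Its poles are the roots, with residues equal to their multiplicities.

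Let $\chi$ be the indicator of the region between $\Gamma'-\eta$ and $\Gamma'+\eta$. In
\[
\Phi(x)=\Phi_0(x+\eta)-\Phi_0(x-\eta)-i\chi(x)D'(x),
\]
extended periodically, the jumps cancel. Hence $\Phi$ is meromorphic and has the same principal parts as $\fa'/\fa$. The difference $\fa'/\fa-\Phi$ is entire in $z$ and vanishes at $z=0$, so it has a periodic primitive.

The real part of this primitive is bounded as $\re x\to-\infty$. Indeed, the explicit terms of $\Phi$ integrate to those of \eqref{eq:global}. The remaining term integrates to $i\int\vartheta\,d\nu$, which is bounded there: $\nu_c$ is finite with bounded density, and $\vartheta$ has only logarithmic singularities. By Liouville's theorem $\fa'/\fa=\Phi$.

Now integrate from $+\infty$ to a point of $\Gamma$, or to $x_j$, without crossing $\Gamma\pm\eta$. This gives
\[
\fa=\exp i\bigl(2\phi+(\pi-2\gamma)m-\chi D+W\bigr),
\]
with the branches chosen above. The lemma follows, since $\fa(x_j)=-1$.
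\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
We have $W(-\infty)=(\pi-2\gamma)m$. So \eqref{eq:mass} and Lemma~\ref{lem:rep} give
\begin{equation}
\label{eq:m}
A=2\pi M-(3\pi-2\gamma)m,\qquad m=-\frac{\phi+\pi k}{2(\pi-\gamma)}\quad\text{for some }k\in\Z.
\end{equation}
The antisymmetry of $\vartheta$ gives
\begin{equation}
\label{eq:sum}
\int W\,d\nu_c+\sum_jW(x_j)\equiv0.
\end{equation}

We evaluate the integral using $W=D-A-Z$. Taking $\fa^{\pm1}$ as the variable, we have $\int_{\Gamma_\pm}Z\,dL_\pm=\pm i\pi^2/12$ and $\int_{\Gamma_\pm}dL_\pm=-\log2$. The terms containing $dL_\pm$ therefore contribute $B-\pi/12$, where
\[
B=\frac1{2\pi i}\int_{\Gamma_+}D\,dL_+-\frac1{2\pi i}\int_{\Gamma_-}D\,dL_- .
\]
With $D_*=D(x_*)$, the other two terms are
\begin{align*}
\frac1{2\pi}\int_{\Gamma_-}W\,d(Z-D)&=\frac{(D_*-A)^2-(\pi-2\gamma)^2m^2}{4\pi},\\
\frac1{2\pi}\int_{\Gamma_0}W\,dD&=\frac{A^2-(D_*-A)^2}{4\pi}+\frac1{2\pi}\int_{\Gamma_0}D\,dZ .
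\end{align*}
Thus \eqref{eq:sum} reads
\[
I+\frac{A^2-(\pi-2\gamma)^2m^2}{4\pi}-MA+\pi M-\frac\pi{12}\equiv0,
\qquad I=B+\sum_jn_jD(x_j)+\frac1{2\pi}\int_{\Gamma_0}D\,dZ .
\]
Insert the value of $A$ from \eqref{eq:m}. Since $M^2-M$ is even, we obtain $I\equiv\pi/12-2(\pi-\gamma)m^2$. This says that $-I/2\pi\in\mathcal Q$.

It remains to compare $I$ with $J$. Integrate $D\,d\log\Lambda$ around the half-strip between $\Gamma_0-\eta$ and $\Gamma_0$. The poles and zeros of $\Lambda$ inside it come from the roots with $n_j=1$. The two long sides combine by \eqref{eq:riccati}, and we find
\[
\sum_jn_jD(x_j)+\frac1{2\pi}\int_{\Gamma_0}D\,dZ=\frac1{2\pi i}\int_{x_*-\eta}^{x_*}D\,d\log\Lambda .
\]
Use $\Lambda=\tau/(1+1/\fa)$ on the upper half of this segment, and $\Lambda(x-\eta)=(1+\fa(x))/\tau(x)$ on the lower half. The right hand side becomes
\[
\frac1{2\pi i}\Bigl(\int_{x_*-\eta/2}^{x_*+\eta/2}D\,d\log\tau-\int_{x_*}^{x_*+\eta/2}D\,dL_++\int_{x_*}^{x_*-\eta/2}D\,dL_-\Bigr).
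\]
On adding $B$, the integrals of $D\,dL_\pm$ cancel, except on paths at distance at least $\gamma/4$ from the real axis. These tend to zero as $x_*\to-\infty$. Hence $I\to J$. The set $\mathcal Q$ is closed, so the theorem follows.
\end{proof}

\section{Multiplicities}
\label{sec:count}

\subsection{The free fermion point}

The following calculation is a special case of \cite{BW}.

\begin{lemma}
\label{lem:free}
Theorem~\ref{thm:main} holds for $\gamma=\pi/2$, $\zeta_1=\zeta_2=0$, $\rho_1=\rho_2=\sqrt2$ and $|\re\phi|\le\pi/4$.
\end{lemma}

\begin{proof}
Here $v=2$ and $g_1=g_2=\cosh^2x\cosh2x$. With $L=N+1$, formula \eqref{eq:E0} gives $E^0_N=-2L/\pi$.

Add sites $0$ and $N+1$, and multiply the two boundary terms by $\sigma^x_0$ and $\sigma^x_{N+1}$ respectively. The new operator is two copies of $H_N(\phi)\oplus H_N(\phi+\pi)$, the summands being distinguished by $\sigma^x_0\sigma^x_{N+1}$. After a Jordan-Wigner transformation it is quadratic in the $2L$ fermions
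\[
(c_0^\dagger-c_0)/\sqrt2,\ \ c_1^\dagger,\dots,c_N^\dagger,\ \ (c_{N+1}^\dagger+c_{N+1})/\sqrt2,\ \ c_N,\dots,c_1,
\]
and $\sigma^x_0\sigma^x_{N+1}$ is their parity up to a sign. Commutation with the Hamiltonian acts on them as hopping on a ring, in the order listed. The two amplitudes on each bond have product $1$, and the product around the ring is $(-1)^Ne^{2i\phi}$. The eigenvalues of this action are therefore $\pm\varepsilon_j$, where
\[
\varepsilon_j=2\sin\frac{\phi+\pi(j+\frac12)}L,\qquad 0\le j<L.
\]

The off-diagonal entries of $H_N(0)$ are minus the absolute values of those of $H_N(\pi)$. So the fermionic vacuum belongs to $H_N(0)$. By analytic continuation in $\phi$, the spectrum of $H_N(\phi)$ consists of
\[
-\frac12\sum_j\varepsilon_j=-\frac{\cos(\phi/L)}{\sin(\pi/2L)}=E^0_N+\frac{2\pi}L\Bigl(\frac{\phi^2}{2\pi^2}-\frac1{24}\Bigr)+O(L^{-3})
\]
plus any sum of an even number of distinct modes $\varepsilon_j$.

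Only boundedly many modes, with $j$ near $0$ or near $L-1$, occur in a low-lying state. Their rescaled energies tend to $j+\frac12\pm\phi/\pi$ with $j\ge0$. By Jacobi's triple product identity the limiting spectrum has the generating function
\[
\sum_{k\in\Z}y^{(\phi+2\pi k)^2/2\pi^2-1/24}\prod_{n\ge1}(1-y^n)^{-1},
\]
which is that of $\mathcal S$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Let the parameters converge to a point with $\im\phi\ne0$. By Proposition~\ref{prop:limit} and Theorem~\ref{thm:quant}, any sequence of eigenvalues of $\hat H_N$ with real parts bounded above is bounded, and its limit points lie in $\mathcal Q$. For fixed $N$ the matrix $\hat H_N$ is continuous up to $\gamma=\pi/2$. Hence this statement, and the bound $\re\lambda\ge-C$, remain true when $\gamma=\pi/2$ occurs in the sequence.

\emph{Non-real $\phi$.} Transposition reverses the sign of $\phi$, so we may assume that $\im\phi>0$. Join the given parameters to a point covered by Lemma~\ref{lem:free}, by a path along which $\im\phi>0$. The elements of $\mathcal Q$ move continuously along the path. They never collide, because different $k$ give different imaginary parts.

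By compactness of the path, for large $N$ all eigenvalues with real part below a given bound are uniformly close to $\mathcal Q$. The number of eigenvalues near the element labelled $(k,n)$ is therefore constant along the path. By Lemma~\ref{lem:free} it is $p(n)$ if $k$ is even and $n\ge0$, and it is zero otherwise. This proves the theorem for non-real $\phi$.

\emph{Real $\phi$.} Let $\phi_0\in\R$, and let $\phi$ range over a disc about $\phi_0$. Let $\lambda_1(\phi),\dots,\lambda_s(\phi)$ be those elements of $\mathcal S$ whose real part is at most $K+2$ somewhere on the disc. Choose $C$ such that all eigenvalues satisfy $\re\lambda\ge-C$ there. For $l>0$ put
\[
u_N(\phi)=\max_{\lambda\in\operatorname{spec}\hat H_N(\phi)}\log\Bigl|e^{-l\lambda}\prod_{i=1}^s\frac{\lambda-\lambda_i(\phi)}{\lambda+C+1}\Bigr| .
\]
This is the logarithm of the spectral radius of a holomorphic matrix function, and so it is subharmonic \cite{V68}. It is bounded above uniformly in $N$.

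For non-real $\phi$, the case already proved gives
\[
\limsup_N u_N(\phi)\le-l(K+2)+C',
\]
with $C'$ independent of $l$. By the sub-mean value inequality and Fatou's lemma, the same bound holds for $u_N(\phi_N)$ whenever $\phi_N\to\phi_0$. Now let $l\to\infty$. It follows that all eigenvalues of $\hat H_N(\phi_N)$ with real part at most $K+1$ approach the set of the $\lambda_i(\phi_0)$.

Draw small circles around the $\lambda_i(\phi_0)$ with real part less than $K$. For $N$ large and $\phi$ near $\phi_0$, no eigenvalue lies on these circles. The number of eigenvalues inside each of them is then the same at $\phi_0$ as at a nearby non-real $\phi$, where it is known.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:fusion}}
\label{ap:fusion}

Take two auxiliary spaces $a$ and $b$, let $u=x-\eta$, and put
\begin{gather*}
\mathcal K^L=K^L_a(u)R_{ab}(2u+\eta)K^L_b(u+\eta),\qquad
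\mathcal K^R=K^R_b(u+\eta)R_{ab}(-2u-3\eta)K^R_a(u),\\
\mathcal L_n=R_{an}(u)R_{bn}(u+\eta).
\end{gather*}
The fusion formula \cite{S88,MN92} states that
\[
-\sinh(2x+\eta)\sinh(2x-\eta)\,t^+t^-=\tr_{ab}\bigl(\mathcal K^R\,\mathcal L_N\cdots\mathcal L_1\,\mathcal K^L\,\mathcal L_1\cdots\mathcal L_N\bigr).
\]
Each factor preserves the symmetric subspace of $\C^2_a\otimes\C^2_b$. On the one-dimensional quotient, $\mathcal K^L$, $\mathcal K^R$ and $\mathcal L_n$ act respectively by
\[
\sinh(2x-2\eta)g_1(x),\qquad -\sinh(2x+2\eta)g_2(x),\qquad \sinh(x+\eta)\sinh(x-\eta).
\]
Hence $d\,Y$ is an eigenvalue of minus the trace over the symmetric subspace, divided by $(\sinh(x+\eta)\sinh(x-\eta))^{2N}$.

Let $|1\rangle,|0\rangle,|{-1}\rangle$ be the orthonormal weight basis of this subspace. Conjugate all factors by $\operatorname{diag}(1,\sqrt{\cos\gamma},1)$. A direct calculation gives $\mathcal L_n=\sinh x\cdot L(x)$. Here $L(x)$ is $\sinh(x+\eta)$ on $|1,\uparrow\rangle$ and on $|{-1},\downarrow\rangle$. On the pair $|j,\uparrow\rangle$, $|j+1,\downarrow\rangle$, for $j=0,-1$, it is
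\[
\begin{pmatrix}\sinh(x+j\eta)&i\sin\gamma\sqrt{2\cos\gamma}\\ i\sin\gamma\sqrt{2\cos\gamma}&\sinh(x-(j+1)\eta)\end{pmatrix}.
\]
When $\im x=\gamma/2$ the diagonal entries are complex conjugates. We also have $\sin^2(\gamma/2)+2\sin^2\gamma\cos\gamma=\sin^2(3\gamma/2)$. So on this line $L(x)/|\sinh(x+\eta)|$ is unitary. On the same line $|\sinh x|=|\sinh(x-\eta)|$.

The conjugated matrices $\mathcal K^L$ and $\mathcal K^R$ are $O(e^{6|\re x|})$, uniformly as $\gamma\to\pi/2$. For this it suffices that their entries $\langle\pm1|\cdot|0\rangle$ vanish at $\eta=i\pi/2$, since they are then divisible by $\cos\gamma$. Put $k_\pm(u)=\cosh u\pm i\zeta_1\sinh u$. At $\eta=i\pi/2$ the entry $\langle1|\mathcal K^L|0\rangle$ is a multiple of
\[
k_+(u)\sinh2u+i\cosh2u\;k_+(u+\eta)+i\,k_-(u+\eta)=0 .
\]
The other three entries follow by reversing the spins and exchanging $a$ and $b$.

We conclude that $|d\,Y|\le Ce^{12|\re x|}$ on the line $\im x=\gamma/2$, and by evenness also on $\im x=-\gamma/2$. Between these lines $d\,Y$ is holomorphic, and it has a zero of order at least $2N$ at $x=0$. On the lines $|\tanh(\pi x/2\gamma)|=1$. The proposition now follows from the maximum principle, applied to
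\[
\frac{d(x)Y(x)}{\cosh^{12}x\,\tanh^{2N}(\pi x/2\gamma)},
\]
which is bounded in the strip for each fixed $N$. \qed

\section{Proof of Proposition~\ref{prop:limit}}
\label{ap:limit}

We write $X_N=x_N-X_0$, and increase $X_0$ when necessary. Constants may now depend on $X_0$ and on the bound for $\re\lambda_N$.

Factor $w=\kappa^{2N}w_1$, where $\kappa$ is obtained from $\sinh(x+\eta)\sinh(x-\eta)$ in the same way as $w$ is obtained from $\Delta$. The factor $w_1$ does not depend on $N$. As $\re x\to+\infty$, the function $e^{-4x}w_1(x)$ tends exponentially fast to a non-zero constant, uniformly in horizontal strips. For real $y$ we have
\[
|\kappa(y\pm\eta/2)|=|\sinh(y+\eta)|,\qquad |w_1(y)|\ge\epsilon e^{4|y|},\qquad |w_1(y\pm\eta/2)|\ge\epsilon e^{4|y|}\min(1,|y|).
\]

\subsection{The central strip}

For real $u$ the matrix $R(u)/|\sinh(u+\eta)|$ is unitary. Hence
\[
|t(y\pm\eta/2)|\le Ce^{4|y|}|\sinh(y+\eta)|^{2N},\qquad\text{so}\qquad |\tau_N(y\pm\eta/2)|\le\frac{C}{\min(1,|y|)} .
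\]
By subharmonicity, $|\tau_N|\le C$ for $|\im x|\le\gamma/2$ and $|\re x|\ge1$.

By Proposition~\ref{prop:julia}, the function $C-\log|\tau_N|$ is positive and harmonic on the part of this strip with $1\le\re x\le X_N$. It is bounded on the real axis. It is also bounded on the horizontal sides, because $\tau_N^+\tau_N^-=1+Y$. The boundary Harnack inequality bounds it everywhere at distance at least $1$ from the vertical sides.

We continue $\tau_N$ beyond the strip by $\tau_N^+\tau_N^-=1+Y$, and use \eqref{eq:Y}. For $C\le\re x\le X_N$ this gives
\begin{equation}
\label{eq:central}
|\tau_N|\le C\ \text{ for }|\im x|\le\gamma,\qquad |\tau_N|^{-1}+|\tau_N'|\le C\ \text{ for }|\im x|\le3\gamma/4 .
\end{equation}

\subsection{Quasi-periodicity}

Let $T(x)=\tanh\bigl(\pi(x+\eta/2)/2\gamma\bigr)$. We claim that
\begin{equation}
\label{eq:kappa}
\kappa(x+i\pi)=-\kappa(x)\,T(x)\,T(x+i\pi).
\end{equation}
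Let $\xi$ be a zero of $\sinh(x+\eta)\sinh(x-\eta)$ with $\pm\im\xi>0$. By the functional equation it gives $\kappa$ alternating zeros and poles at the points $\xi\pm(j+\frac12)\eta$, $j\ge0$. It follows that $\kappa(x+i\pi)/\kappa(x)$ has the same divisor as $T(x)T(x+i\pi)$. Both functions are $2\eta$-periodic, and they tend to $-1$ and $1$ respectively as $\re x\to\pm\infty$. This proves the claim.

Since $t$ is periodic, \eqref{eq:kappa} gives $\tau_N(x+i\pi)=\tau_N(x)e^{k_N(x)}$, where
\[
k_N(x)=-2N\log\bigl(T(x)T(x+i\pi)\bigr)+O(e^{-\epsilon\re x}).
\]
We have $-2N\log T(x_N+x)\to-iD(x)$, which will give (S1). For $\re x\ge X_N-1$ we also have $k_N=O(e^{-\epsilon(\re x-X_N)})$.

Take the Cauchy integral of $k_N$ over $[X_N-1,\infty)$ with the kernel $(1-e^{2(x-y)})^{-1}$. It provides a holomorphic function $\varpi$ with $\varpi(x+i\pi)-\varpi(x)=k_N(x)$, which obeys a bound of the same kind for $\re x\ge X_N$. Then $\tau_Ne^{-\varpi}$ is holomorphic on a disc in the variable $z=e^{-2x}$. Put
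\[
M_N=1+\max\{|\tau_N(x)|:\ \re x=X_N,\ -\gamma\le\im x\le\pi-\gamma\}.
\]
The maximum principle and Schwarz's lemma give, for $\re x\ge X_N$ and $|\im x|\le\pi$,
\begin{equation}
\label{eq:UV}
|\tau_N(x)-\tau_N(+\infty)|\le CM_Ne^{-\epsilon(\re x-X_N)} .
\end{equation}

\subsection{The outer strip}

On the strip $\gamma\le\im x\le\pi-\gamma$ the function $\kappa/T$ has neither zeros nor poles. By \eqref{eq:kappa} its modulus on both boundary lines is $|\kappa(\re x+\eta)|$. Put
\[
U(x)=\frac{t(x)\,T(x)^{2N}}{\kappa(x)^{2N}\sinh^4x}.
\]
For real $y$ we have $t(y+\eta)t(y)=\bigl(\Delta(1+Y)\bigr)(y+\eta/2)$. Proposition~\ref{prop:fusion} bounds the right hand side from above, and Proposition~\ref{prop:julia} bounds $|t(y)|$ from below. Using evenness for the second line, on both boundary lines we obtain
\[
|U|\le C/\min(1,|\re x|^2)\qquad\text{for }|\re x|\le X_N .
\]
On the rest of these lines $|U|\le CM_N$, by \eqref{eq:UV} and evenness.

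Seen from a point with $\re x=X_N$, the rest of the lines has harmonic measure $\frac12+o(1)$. At such a point $|U|$ is comparable to $|\tau_N|$. Together with \eqref{eq:central} this gives $M_N\le CM_N^{2/3}$, so $M_N$ is bounded. Consequently $U$ is bounded on the outer strip for $\re x\ge2$.

\subsection{The limit and its energy}

These bounds and the quasi-periodicity show that $\tau_N(x_N+x)$ is locally bounded on $\C$. Let $\tau$ be a limit point. Properties (S1), (S2), (S4) and (S5) follow respectively from the formula for $k_N$, from \eqref{eq:UV}, from \eqref{eq:Y}, and from the bound on $U$.

By \eqref{eq:central} the function $\tau'/\tau$ is bounded far to the left for $|\im x|\le3\gamma/4$. Apply Cauchy's formula to it, with the kernel $(\pi/\gamma)/\sinh(\pi(y-x)/\gamma)$, on half-strips of width $\gamma$. The horizontal sides combine into $(\log\tau^+\tau^-)'$, which is negligible by (S4). Hence $\tau'/\tau=O(e^{\pi\re x/\gamma})$ for $|\im x|\le2\gamma/3$. The limit of $\tau$ is $\pm1$ by (S4), and (S3) holds after a change of sign.

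Finally, apply the same formula to $\tau_N'/\tau_N$ on the rectangle $|\re x|\le R$, $|\im x|\le\gamma/2$, where $R=x_N-X$ and $X>X_0$. Letting $x\to\eta/2$ and using evenness, we get
\[
\frac{\tau_N'(\eta/2)}{\tau_N(\eta/2)}=\frac i{2\gamma}\int_{-R}^R\frac{Y'(y)}{1+Y(y)}\frac{dy}{\sinh(\pi y/\gamma)}+\frac1\gamma\int_{R-\eta/2}^{R+\eta/2}\frac{d\log\tau_N(y)}{\cosh(\pi y/\gamma)} .
\]
By \eqref{eq:Y} and Cauchy's estimate, the first term is at most $CN^{-1}\exp(-\epsilon e^{\pi X/\gamma})$. In the second term, $1/\cosh(\pi y/\gamma)$ is asymptotic to $D(y-x_N)/2N$. Let $N\to\infty$ and then $X\to\infty$. By \eqref{eq:J},
\[
N\,\frac{\tau_N'(\eta/2)}{\tau_N(\eta/2)}\to\frac{\pi iJ}\gamma .
\]
By \eqref{eq:tauN} this says that $\lambda_N\to-J/2\pi$. \qed

\end{document}
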